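\documentclass{article}
\usepackage{amssymb,amsthm,amsmath,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Err}{Err}

\title{Equidistribution and counting of periodic tori\\ for arbitrary lattices}
\author{Claude}
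\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be any lattice in a semisimple Lie group $G$ without compact factor. We count, weighted by volume, the periodic tori of the space of Weyl chambers with a period in a given convex subset of the chamber, and we prove that they equidistribute. The error term is uniform up to the walls. For balls it saves a power, and the multiplicity weight can be removed, as Dang and Li conjectured. For smooth weights the error term is the rate of mixing, up to a polynomial factor, and we prove a converse. The method applies to every Cartan subgroup and gives an asymptotic formula for class numbers of orders generated by units, in every degree.
\end{abstract}

\section{Introduction}

Let $G$ be a connected, real linear, semisimple Lie group with no compact factor. Fix a Cartan decomposition $\fg=\mathfrak k\oplus\mathfrak p$, with maximal compact subgroup $K$, and a maximal abelian subspace $\fa\subset\mathfrak p$, of dimension $r$. Let $\fa^+$ be a closed Weyl chamber and $\fa^{++}$ its interior. Put $A=\exp\fa$ and $M=Z_K(A)$. The norm on $\fa$ comes from the Killing form.

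Let $\Gamma<G$ be a lattice. It may be non-cocompact, it may be reducible, and it may have torsion. Our subject is the compact orbits of $A$ on the space of Weyl chambers $\Gamma\backslash G/M$.

\subsection{Earlier works}

\paragraph{Prime geodesic theorems}
In rank one these orbits are closed geodesics. Huber \cite{Hu} and Margulis \cite{Ma69} counted them, and Bowen \cite{Bow} and Margulis proved their equidistribution. Margulis, Mohammadi and Oh \cite{MMO} treat the joint distribution with holonomies. Sarnak \cite{Sa} turned the count for $\SL_2(\Z)$ into an asymptotic formula for class numbers of real quadratic orders.

\paragraph{Periodic tori in higher rank}
For cocompact lattices, Spatzier \cite{Sp} found the exponential growth rate of the total volume of periodic tori, and Knieper \cite{Kn} studied their distribution. Deitmar \cite{De1,De2} obtained asymptotic formulas from the trace formula, and the case of $\SL_3(\Z)$ is in \cite{DGS}. Weighted Bowen formulas for Anosov actions appear in \cite{GGW,Hum}.

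The closest work is that of Dang and Li. In \cite{DL22} they prove counting and equidistribution with a power saving when the periods range over a large ball. There $\Gamma$ is either cocompact, irreducible and torsion-free, or of finite index in $\SL_d(\Z)$. The published paper \cite{DL26} treats the first class of lattices and also allows dilates of a parallelotope with faces parallel to the walls. Its arXiv version announces the same results for irreducible non-cocompact lattices of higher rank; we do not know of a written proof.

\subsection{Main results}

\begin{defin}
The group $\Lambda(F)$ of \emph{periods} of an $A$-orbit $F\subset\Gamma\backslash G/M$ consists of the $Y\in\fa$ such that $e^Y$ fixes $F$ pointwise. The orbit is a \emph{periodic torus} if $\Lambda(F)$ is a lattice in $\fa$.
\end{defin}

We write $C(A)$ for the set of periodic tori. Lebesgue measure on $\fa$ induces a measure $L_F$ on $F\simeq\fa/\Lambda(F)$, of mass $\vol_\fa(F)$. With $\Sigma^+$ the positive restricted roots and $dm$ the Haar probability on $M$, set
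\[
\delta(Y)=\sum_{\alpha\in\Sigma^+}\dim\fg_\alpha\,|\alpha(Y)|,\qquad
J(Y)=\int_M\big|\det\big(1-\Ad(e^Ym)\big)|_{\fg/(\fa\oplus\mathfrak m)}\big|\,dm .
\]
Let $\fg=\bigoplus_i\fg_i$ be the finest decomposition into ideals such that $\Gamma$ meets each corresponding subgroup $G_i$ in a lattice. For $Y=\sum Y_i$ put $|Y|_\Gamma=\min_i\|Y_i\|$. Thus $|Y|_\Gamma=\|Y\|$ when $\Gamma$ is irreducible. Put $\langle Y\rangle=1+\|Y\|$ and, for $\Omega\subset\fa$,
\[
\Err_\kappa(\Omega)=\sup_{Y\in\Omega}\ \langle Y\rangle^{3r+1}e^{\delta(Y)-\kappa|Y|_\Gamma}.
\]

\paragraph{Main counting result}

\begin{theorem}\label{thm-count}
For every lattice $\Gamma<G$ there is $\kappa>0$ such that, uniformly over all bounded convex sets $\Omega\subset\fa^{++}$,
\[
\sum_{F\in C(A)}|\Lambda(F)\cap\Omega|\,\vol_\fa(F)=\int_\Omega J(Y)\,dY+O\big(\Err_\kappa(\Omega)\big).
\]
\end{theorem}

\paragraph{Main equidistribution result}
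Let $m_\Gamma$ be the invariant probability on $X:=\Gamma\backslash G$, or its image on $\Gamma\backslash G/M$. Let $\Omega_T=\{Y\in\fa^{++}:\|Y\|<T\}$ and $D_T=K\exp(\Omega_T)K$, and fix a Haar measure $\vol$ on $G$. The norm $|f|_{Lip}$ includes the supremum norm.

\begin{theorem}\label{thm-equid}
For every lattice $\Gamma<G$ there are $\kappa,u>0$ such that the following hold for all bounded Lipschitz functions $f$ on $\Gamma\backslash G/M$.
\begin{itemize}
\item[(i)] For every bounded convex set $\Omega\subset\fa^{++}$,
\[
\sum_{F\in C(A)}|\Lambda(F)\cap\Omega|\int_Ff\,dL_F=\int f\,dm_\Gamma\int_\Omega J(Y)\,dY+O\big(|f|_{Lip}\Err_\kappa(\Omega)\big).
\]
\item[(ii)] Put $n_T(F)=|\Lambda(F)\cap\Omega_T|$. There is $C_G>0$, independent of $\Gamma$, such that for $T\ge1$
\[
\frac1{\vol(D_T)}\sum_{F\in C(A)}n_T(F)\int_Ff\,dL_F=C_G\int f\,dm_\Gamma+O\big(e^{-uT}|f|_{Lip}\big).
\]
The same formula holds with $n_T(F)$ replaced by $\min\{1,n_T(F)\}$.
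\end{itemize}
\end{theorem}

The last assertion proves the conjecture in \cite[Remark 1.4, item 7]{DL22}.

\paragraph{Other Cartan subgroups and the error term}
Let $H$ be either $AM$ or a Cartan subgroup of $G$. After a conjugation, $H=A_H\times(H\cap K)$ with $A_H=\exp\fa_H$ and $\fa_H\subset\fa$. For $h\in H$ let $Y_h\in\fa_H$ be the logarithm of its first component. With $z$ running over the eigenvalues of $\Ad h$ on $\fg/\fh$, counted with multiplicity, set
\[
\Delta(h)=\prod_z|1-z|,\qquad \sigma(h)=\min\big\{1,\min_z|1-z|\big\},\qquad H'=\{h:\Delta(h)\neq0\}.
\]
Let $dh$ be the product of Lebesgue measure on $\fa_H$ and the Haar probability on $H\cap K$. It induces a measure $L_O$ on each $H$-orbit $O\subset X$. We compare two measures on $X\times H$:
\begin{equation}\label{eq-mu}
\mu_c(\Phi)=\sum_{O\text{ compact}}\int_O\ \sum_{h\in H',\ yh=y}\Phi(y,h)\,dL_O(y),\qquad
\nu(\Phi)=\int_X\int_H\Phi(x,h)\Delta(h)\,dh\,dm_\Gamma(x).
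\end{equation}
Put $U(Y)=\{h\in H:\|Y_h-Y\|\le1\}$. A \emph{rate of mixing} is a function $\xi$ on $\fa$ that bounds the decay of correlations on $X$; see Definition \ref{def-mix}.

\begin{theorem}\label{thm-general}
Let $\Gamma<G$ be any lattice.
\begin{itemize}
\item[(i)] Let $\xi$ be a rate of mixing. There is $N$ such that, if $Y\in\fa_H$ satisfies $|Y|_\Gamma\ge2$, if $0<\sigma_0\le1$, and if $\Phi$ is smooth and supported in $X\times\{h\in U(Y):\sigma(h)\ge\sigma_0\}$, then
\[
|\mu_c(\Phi)-\nu(\Phi)|\ll\sigma_0^{-N}\|\Phi\|_{C^N}\,\langle Y\rangle^{2r}e^{\delta(Y)}\xi(Y).
\]
\item[(ii)] There is $\kappa>0$ such that, for every bounded convex $\Omega\subset\fa_H$ and every bounded Lipschitz $\Phi$, writing $\mathbf 1_\Omega$ for the indicator of $\{Y_h\in\Omega\}$,
\[
|\mu_c(\mathbf 1_\Omega\Phi)-\nu(\mathbf 1_\Omega\Phi)|\ll|\Phi|_{Lip}\Err_\kappa(\Omega).
\]
\item[(iii)] Let $H=AM$. There is a finite union $\mathcal E$ of hyperplanes of $\fa$ with the following property. Given $f_1,f_2\in C_c^\infty(X)$, there is $C>0$ such that for each $Y\in\fa^+$ with $\dist(Y,\mathcal E)\ge C$ there is a smooth $\Phi_Y$ with
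\[
\mu_c(\Phi_Y)-\nu(\Phi_Y)=e^{\delta(Y)}\Big(\int f_1(x)f_2(xe^Y)\,dm_\Gamma-\int f_1\,dm_\Gamma\int f_2\,dm_\Gamma\Big).
\]
It is supported where $\|Y_h-Y\|\le C$ and $\sigma(h)\ge1/2$, and each of its $C^N$ norms is bounded independently of $Y$.
\end{itemize}
\end{theorem}

By (iii), any error term in (i) also bounds the correlations away from $\mathcal E$. In this sense (i) is optimal for $H=AM$, apart from the polynomial factor.

\paragraph{Class numbers}
Let $d\ge2$. Let $\mathcal P(Q)$ be the set of real polynomials
\[
p=t^d+a_1t^{d-1}+\dots+a_{d-1}t+(-1)^d
\]
with Mahler measure at most $Q$. If $p$ is integral and irreducible, with $r_1$ real roots and $r_2$ pairs of complex roots, put
\[
\mathcal V(p)=2^{r_1}(2\pi)^{r_2}\sum_{[I]}\frac{\mathrm{Reg}(\mathcal O_I)}{w(\mathcal O_I)}.
\]
The sum is over all classes of fractional ideals of $\Z[t]/(p)$, invertible or not. Here $\mathcal O_I$ is the multiplier ring of $I$, $\mathrm{Reg}$ its regulator and $w$ its number of roots of unity.

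\begin{cor}\label{cor-class}
There is $u>0$ such that, as $Q\to\infty$,
\[
\sum_{p\in\mathcal P(Q)\cap\Z[t]\text{ irreducible}}\mathcal V(p)=\int_{\mathcal P(Q)}|\disc p|^{1/2}\,da_1\cdots da_{d-1}+O(Q^{2d-2-u}),
\]
and the integral is $\asymp Q^{2d-2}$.
\end{cor}

\begin{rem}
1. If $\Gamma$ is irreducible, Theorem \ref{thm-equid}(i) is an asymptotic formula for cones, tubes and strips along a wall. It remains one for the part in $\fa^{++}$ of a ball of radius $e^{-\kappa'\|Y\|}$, with $\kappa'$ small, around any large $Y\in\fa^+$. Near the walls the density $J$ cannot be replaced by $e^{\delta}$. For a product of lattices one cannot replace $|Y|_\Gamma$ by $\|Y\|$, since the periods in each factor are discrete.

2. The exponent $\kappa$ depends only on $G$ and on the mixing estimate. By \cite{Oh02} it is therefore independent of $\Gamma$ when $G$ is simple of rank at least two. For $G=\SL_d(\R)$ with $d\ge3$, that paper allows
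$\xi(Y)=\exp\big(-(\frac12-\epsilon)\sum_{i\le d/2}(Y_i-Y_{d+1-i})\big)$
for $Y=\mathrm{diag}(Y_1,\dots,Y_d)\in\fa^+$.

3. Formulas in the spirit of Corollary \ref{cor-class}, with other orderings, are known for real quadratic orders \cite{Sa} and cubic orders \cite{DH,DGS}. They are also known under local conditions, in prime degree and for totally complex quartic fields \cite{De1,De2,DP}.

4. Ordering tori by discriminant is a different problem. See \cite{ELMV} for cubic fields and the preprint \cite{OAI} for fields of prime degree.

5. We leave two problems open. Our exponent $\kappa$ for sharp cutoffs is not optimal; the best exponent is unknown even for $\SL_2(\Z)$. Also, we do not remove the weight $\vol_\fa(F)$, so we do not determine the growth rate of the number of conjugacy classes, which is discussed in \cite{Kn,DL26,Oh25}.
\end{rem}

\subsection{On the proof of the main theorem}

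As in Selberg's trace formula, we write $\mu_c(\Phi)$ as the integral of an automorphic kernel on the diagonal. We estimate the kernel by mixing, in the manner of lattice point counting \cite{GN}. At a point $x$ the error is proportional to the inverse volume of the unit ball around $x$, which is very large in the cusps. However, its integral over a region is bounded by the number of unit balls needed to cover the region. Compact orbits with a period of size $T$ stay within distance $O(T)$ of the base point, and that region is covered by $O(T^r)$ unit balls. So the cusps cost only a polynomial factor. A net of polynomial size plays a similar role in the work of Eskin and Mirzakhani on moduli space \cite{EM}.

The kernel also sees non-compact orbits that have a period. We show that these reach the far cusp in time $O(T)$, so they carry little mass. Comparing masses at two heights by moving along an orbit is an idea of \cite[\S6.3]{DL22}, related to \cite{TW}. For $\SL_d(\Z)$ and $H=AM$, Lemma \ref{lem-low} and the first assertion of Lemma \ref{lem-out} are in \cite[\S6]{DL22}, with different proofs.

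\subsection*{Organization of the paper}
Section 2 collects background. Section 3 locates periodic orbits relative to the cusps, and Section 4 contains the kernel estimates. Theorem \ref{thm-general} is proved in Section 5, Theorems \ref{thm-count} and \ref{thm-equid} in Section 6, and Corollary \ref{cor-class} in Section 7.

\paragraph{Notation.}
Implied constants may depend on $G$, $\Gamma$, $H$ and $\xi$. The $C^N$ norms are supremum norms of derivatives along left-invariant vector fields.

\section{Background}

\begin{center}
\fbox{\begin{minipage}{.75\textwidth}
Until Section 6, $\Gamma$ is any lattice in $G$, and $H$ is $AM$ or a Cartan subgroup, in the position fixed above.
\end{minipage}}
\end{center}

\subsection{Volumes and mixing}
Give $\fg$ the inner product defined by the Killing form and the Cartan involution, and give $G$ the associated left-invariant metric. The closed balls $B(s)$ around $e$ are symmetric and normalized by $K$, and $B(s)B(t)\subset B(s+t)$. For $s\ge1$, the volume of $B(s)$ and the norm of $\Ad g$ for $g\in B(s)$ are $e^{O(s)}$. Let $m_G$ be the Haar measure that induces $m_\Gamma$. Let $X_S$ be the image of $B(S)$ in $X$. The stabilizer of $x=\Gamma g$ is $\Gamma_x=g^{-1}\Gamma g$.

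Let $\underline a:G\to\fa^+$ be the Cartan projection, and put $\mathcal D(Y)=\{g:\|\underline a(g)-\underline a(e^Y)\|\le10\}$. This set contains $B(4)U(Y)B(4)$. The Cartan integration formula gives $m_G(\mathcal D(Y))\ll e^{\delta(Y)}$.

\begin{lem}\label{lem-vol}
There is $\eta_0>0$ such that, for all $h\in H$,
\begin{align*}
m_G\big(B(\eta)\cap hB(\eta)h^{-1}\big)&\asymp\eta^{\dim G}e^{-\delta(Y_h)}&&(0<\eta\le\eta_0),\\
m_G\big(B(\eta)hB(\eta)\big)&\ll\eta^{\dim G}e^{\delta(Y_h)}&&(0<\eta\le3).
\end{align*}
\end{lem}
\begin{proof}
The operator $\Ad h$ is normal, and its eigenvalues outside the unit circle have product of modulus $e^{\delta(Y_h)}$. Exponential coordinates then give the first estimate. For $B=B(\eta)$ we have $\mathbf 1_{B^2}*\mathbf 1_{hB^2}\ge m_G(B\cap hBh^{-1})$ on $BhB$. Integrating gives the second.
\end{proof}

\begin{defin}\label{def-mix}
Let $\xi:\fa\to(0,1]$ be invariant under the Weyl group, with $\log\xi$ Lipschitz. It is a \emph{rate of mixing} if there is an $L^2$ Sobolev norm $\mathcal S$, of some order $n_0$, such that for all $g\in G$ and $f_1,f_2\in C_c^{n_0}(X)$,
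\[
\Big|\int f_1(x)f_2(xg)\,dm_\Gamma-\int f_1\,dm_\Gamma\int f_2\,dm_\Gamma\Big|\ll\xi(\underline a(g))\,\mathcal S(f_1)\mathcal S(f_2).
\]
\end{defin}

\begin{fact}\label{fact-mix}
For some $\kappa_0>0$, the function $e^{-\kappa_0|Y|_\Gamma}$ is a rate of mixing.
\end{fact}

For irreducible $\Gamma$ this is exponential mixing. It follows from the strong spectral gap; see \cite[\S3]{KM} and \cite{KS}. In general, lift to the finite cover $\prod_i(\Gamma\cap G_i)\backslash G_i$, and let $E_i$ be the average over the $i$-th factor. The operators $E_1\cdots E_{i-1}(1-E_i)$ decompose the functions of mean zero into orthogonal invariant subspaces. On the $i$-th subspace, apply the irreducible case in the $i$-th variable and Cauchy--Schwarz in the others.

\subsection{Reduction theory}
Let $\Gamma^{(i)}$ be the projection of $\Gamma$ to the adjoint group $G^{(i)}$ of $\fg_i$. It is an irreducible lattice, and $X$ is a finite cover of the product of the spaces $X^{(i)}=\Gamma^{(i)}\backslash G^{(i)}$ \cite[Ch.~V]{Ra}.

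Suppose that $X^{(i)}$ is neither compact nor of real rank one. By Margulis' arithmeticity theorem \cite[Ch.~IX]{Ma91}, $G^{(i)}=\mathbf G(\R)^\circ$ for an adjoint $\Q$-simple group $\mathbf G$, and $\Gamma^{(i)}\subset\mathbf G(\Q)$ is commensurable with $\mathbf G(\Z)$. Then $\Gamma^{(i)}$ preserves a lattice $\fg_\Z\subset\fg_i$ of rational vectors, which we take closed under the bracket. We call such a factor \emph{arithmetic}.

\begin{fact}\label{fact-red}
There are $c>0$ and $S_0\ge1$ such that, for $S\ge S_0$:
\begin{itemize}
\item[(R1)] $X_S$ is covered by $O(S^r)$ sets of the form $xB(1)$;
\item[(R2)] $m_\Gamma(X\setminus X_S)\ll e^{-cS}$;
\item[(R3)] if $x\notin X_S$, there is a nilpotent $v\in\fg\setminus\{0\}$ with $\exp v\in\Gamma_x$ and $\|v\|\ll e^{-cS}$.
\end{itemize}
\end{fact}

These statements pass to products and finite covers, so it suffices to check them on a non-compact $X^{(i)}$. By \cite{Bo} in the arithmetic case and \cite{GR} in rank one, this space is the union of finitely many Siegel sets $\Gamma q\,\mathcal C\exp(\mathfrak c)K$, with the following properties. The cone $\mathfrak c$ has dimension at most the real rank, and the sets $e^{-Z}\mathcal Ce^Z$, $Z\in\mathfrak c$, are uniformly bounded. Haar measure has density $O(e^{-c\|Z\|})$ in the coordinate $Z$. The group $q^{-1}\Gamma q$ contains a unipotent element $\exp v\ne e$ with $\|\Ad(e^{-Z})v\|\ll e^{-c\|Z\|}$ on $\mathfrak c$.

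For $x\in X_S$, non-trivial elements of $\Gamma_x$ are at distance at least $e^{-O(S)}$ from $e$. Hence a point with coordinate $Z$ is at distance $\asymp\|Z\|$ from the base point, up to an additive constant. The three statements follow.

\subsection{The subgroup $H$}
Let $\fq=\fh^\perp$, which is $\Ad(H)$-invariant. An element of $\fg$ is \emph{hyperbolic} if its adjoint action is diagonalizable over $\R$.

\begin{lem}\label{lem-H}
\begin{itemize}
\item[(i)] Let $h\in H'$. The hyperbolic elements fixed by $\Ad h$ are exactly those of $\fa_H$. If $xh=x$ and $xA_H$ is bounded, then $\Gamma_x\cap H$ is cocompact in $H$.
\item[(ii)] For each $g\in G$ there are $O(1)$ cosets $kH$ with $k^{-1}gk\in H'$.
\item[(iii)] We have $\Delta(h)\ll e^{\delta(Y_h)}$. For $h\in H'$, the operator $R(h)=((1-\Ad h)|_\fq)^{-1}$ has norm at most $1/\sigma(h)$.
\item[(iv)] There is a finite union $\mathcal Z$ of closed subgroups of positive codimension in $H$ such that $\sigma(h)\gg\min\{1,\dist(h,\mathcal Z)\}$.
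\end{itemize}
\end{lem}
\begin{proof}
(i) The centralizer $G_h$ has Lie algebra between $\fa_H$ and $\fh$, which gives the first claim. It also shows that $G_h/A_H$ is compact and that $G_h\cap H$ is open in $G_h$. Since $\Gamma$ is discrete, the orbit map $(\Gamma_x\cap G_h)\backslash G_h\to X$ is proper. So if $xA_H$ is bounded, then $\Gamma_x\cap G_h$ is cocompact in $G_h$, and the second claim follows.

(ii) An element that conjugates one element of $H'$ to another normalizes $\fa$ if $H=AM$, by (i). It normalizes $\fh$ if $H$ is a Cartan subgroup. In both cases $H$ has finite index in this normalizer.

(iii) This follows from the description of $\Ad h$ in the proof of Lemma \ref{lem-vol}.

(iv) If $H=AM$, the eigenvalues on $\fq$ have moduli $e^{\alpha(Y_h)}$, and we take the subgroups $\{\alpha(Y_h)=0\}$. Otherwise the eigenvalues are the root characters of $H$, and we take their kernels.
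\end{proof}

We denote by $\mu$ the measure defined like $\mu_c$ in \eqref{eq-mu}, with the sum over all $H$-orbits. Since $A_H$ is central in $H$, the measure $\mu$ is invariant under $(y,h)\mapsto(ye^Z,h)$ for $Z\in\fa_H$.

\section{Periodic orbits and the cusps}

\begin{lem}\label{lem-low}
There is $C_1>0$ such that, if $h\in H'$, $xh=x$ and $xH$ is compact, then $x\in X_{C_1\langle Y_h\rangle}$.
\end{lem}
\begin{proof}
Suppose that $x\notin X_{C_1\langle Y_h\rangle}$, and take $v$ from (R3). The vectors $v_j=\Ad(h)^jv$, for $0\le j<\dim G$, are nilpotent, and $\exp v_j\in\Gamma_x$. Their norms are at most $e^{O(\|Y_h\|)}\|v\|$. If $C_1$ is large, the $\exp v_j$ therefore lie in a Zassenhaus neighbourhood and generate a nilpotent group \cite[Theorem 8.16]{Ra}.

The Zariski closure $\mathbf U$ of this group in the adjoint group is connected, nilpotent and generated by unipotent elements, so it is unipotent. Its Lie algebra is generated by the $v_j$. Their span is $\Ad h$-invariant by Cayley--Hamilton, so $h$ normalizes $\mathbf U$.

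By Borel and Tits \cite[\S3]{BT}, there is a parabolic subgroup defined over $\R$ that contains the normalizer of $\mathbf U$ and whose unipotent radical contains $\mathbf U$. The semisimple element $h$ lies in a Levi factor of it. Hence $\Ad h$ fixes a hyperbolic element $Z$ such that $\ad Z$ has positive eigenvalues on the unipotent radical. By Lemma \ref{lem-H}(i), $Z\in\fa_H$.

The stabilizer of $xe^{tZ}$ contains the non-trivial element $\exp(\Ad(e^{-tZ})v)$, which tends to $e$ as $t\to+\infty$. This is impossible on the compact set $xH$.
\end{proof}

\begin{lem}\label{lem-out}
There are $C_2>0$ and a finite union $\mathcal E$ of hyperplanes of $\fa_H$ with the following properties. Let $h\in H'$ with $|Y_h|_\Gamma>0$, and suppose that $xh=x$ and $xH$ is not compact. Then $Y_h\in\mathcal E$. If moreover $x\in X_S$ with $S\ge\langle Y_h\rangle$, there is $Z\in\fa_H$ with $\|Z\|\le C_2S$ and $xe^Z\notin X_{2S}$.
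\end{lem}
\begin{proof}
By Lemma \ref{lem-H}(i), $xA_H$ is unbounded. So for some $i$, the image of $x$ in $X^{(i)}$ has an unbounded orbit under $\exp(\fa_H\cap\fg_i)$. This factor is not compact. It is not of rank one either: otherwise the $i$-th component of $Y_h$ would span $\fa_H\cap\fg_i$, and the orbit would be bounded. So the factor is arithmetic. The map $X\to X^{(i)}$ does not increase distances, so we may work in this factor and drop the index.

Write $x=\Gamma g$ and $\gamma=ghg^{-1}\in\mathbf G(\Q)$. The connected centralizer $\mathbf Z$ of $\gamma$ is a reductive $\Q$-group, and $\mathbf Z(\R)$ contains $gA_Hg^{-1}$. Hence $\mathbf Z(\Z)\backslash\mathbf Z(\R)$ is not compact. By the compactness criterion \cite[\S8]{Bo}, $\mathbf Z$ contains a non-trivial $\Q$-split torus. The derivative of a non-trivial cocharacter of this torus has the form $\Ad(g)Z_0$ with $Z_0\in\fa_H$, by Lemma \ref{lem-H}(i).

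Let $\fu\ne0$ be the sum of the eigenspaces of $\ad Z_0$ with positive eigenvalue. Then $\fu'=\Ad(g)\fu$ is a rational subspace. Since $\fu$ is a sum of weight spaces of $\fa_H$, only finitely many $\fu$ occur. For each of them, fix $Z_\fu\in\fa_H$ whose eigenvalues on $\fu$ are at least $1$.

The element $\gamma$ preserves the lattice $\fu'\cap\fg_\Z$, so $\mathrm{tr}(\ad Y_h|_\fu)=0$. This linear form is positive at $Z_\fu$. The first assertion follows.

For the second, choose $g\in B(S)$. Call an integral vector or matrix \emph{small} if its entries in a fixed basis of $\fg_\Z$ are $e^{O(S)}$. By Cramer's rule, the kernel of a small matrix is spanned by small vectors. As $\Ad\gamma$ is small, $\mathfrak z=\ker(\Ad\gamma-1)$ has a basis of small vectors.

Consider the condition on $w\in\fg$ that $\ad w$ have $\dim\fg-\mathrm{rank}\,\fg_{\mathbb C}$ distinct non-zero eigenvalues. It is the non-vanishing of a fixed polynomial. This polynomial is not identically zero on $\mathfrak z$, since $\mathfrak z$ contains a Cartan subalgebra. So the condition holds for some combination $w$ of our basis with bounded integer coefficients, and this $w$ is small.

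Now $w$ commutes with $\Ad(g)Z_0$. Therefore $\ad w$ preserves $\fu'$, and the Cartan subalgebra $\ker\ad w$ meets $\fu'$ trivially. Let $p$ be the characteristic polynomial of $\ad w$ on $\fu'$. Its coefficients are integers of size $e^{O(S)}$. Its roots are simple eigenvalues of $\ad w$, so $\fu'=\ker p(\ad w)$. Thus $\fu'$ contains a small vector $v\ne0$.

For $t\ge0$ we obtain $\|\Ad(ge^{tZ_\fu})^{-1}v\|\le e^{O(S)-t}$. On the other hand, if $\Gamma g'\in X_{2S}$, all non-zero vectors of $\Ad(g')^{-1}\fg_\Z$ have norm at least $e^{-O(S)}$. So $Z=tZ_\fu$ works when $t$ is a large constant times $S$.
\end{proof}

\section{Kernels and periodic orbits}

Fix a rate of mixing $\xi$. For a function $\varphi$ on $G$ and $x\in X$, put
\[
\Theta_\varphi(x)=\sum_{t\in\Gamma_x}\varphi(t),\qquad\omega(x)=|\Gamma_x\cap B(2)|.
\]

\subsection{The kernel estimate}

\begin{lem}\label{lem-omega}
For $S\ge1$ we have $\int_{X_S}\omega\,dm_\Gamma\ll S^r$.
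\end{lem}
\begin{proof}
Let $b=|\Gamma_x\cap B(4)|$. For $y\in xB(1)$ we have $\omega(y)\le b$, and there are at least $b$ elements $k\in B(5)$ with $xk=y$. Hence $\int_{xB(1)}\omega\,dm_\Gamma\le b\,m_\Gamma(xB(1))\le m_G(B(5))$. Now apply (R1).
\end{proof}

For $\chi\in C_c(G)$ put $\chi_x(y)=\sum_{k:\,xk=y}\chi(k)$ and $\check\chi(g)=\chi(g^{-1})$. Let $[s]$ be the Dirac mass at $s\in G$. Unfolding gives $\int\chi_x\,dm_\Gamma=\int\chi\,dm_G$ and
\begin{equation}\label{eq-corr}
\int_X\chi_x(y)\chi'_x(ys)\,dm_\Gamma(y)=\sum_{t\in\Gamma_x}\int_G\chi(a)\chi'(t^{-1}as)\,da=\Theta_{\chi*[s]*\check\chi'}(x).
\end{equation}
Suppose that $\chi$ and $\chi'$ are supported in $B(1)$. The sum defining $\chi_x$ then has at most $\omega(x)$ terms. The inequality $\|\cdot\|_2^2\le\|\cdot\|_\infty\|\cdot\|_1$ gives $\mathcal S(\chi_x)^2\ll\|\chi\|_{C^{n_0}}^2\,\omega(x)$. Integrate \eqref{eq-corr} against a bounded function $\varphi(s)$ supported in $\mathcal D(Y)$. By mixing,
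\begin{equation}\label{eq-smoothed}
\Big|\Theta_{\chi*\varphi*\check\chi'}(x)-\int\chi\int\chi'\int\varphi\Big|\ll\|\chi\|_{C^{n_0}}\|\chi'\|_{C^{n_0}}\|\varphi\|_1\,\xi(Y)\,\omega(x).
\end{equation}

Let $\mathcal N_j(\varphi)$ be the largest supremum norm of a derivative of $\varphi$ along at most $j$ left-invariant and at most $j$ right-invariant vector fields, taken from fixed bases.

\begin{prop}\label{prop-kernel}
There is $N_0$ such that, for every smooth $\varphi$ supported in $\mathcal D(Y)$ and every $x\in X$,
\[
\Big|\Theta_\varphi(x)-\int\varphi\,dm_G\Big|\ll\mathcal N_{N_0}(\varphi)\,e^{\delta(Y)}\xi(Y)\,\omega(x).
\]
\end{prop}
\begin{proof}
A parametrix for a high power of an invariant elliptic operator gives $[e]=\chi_1*P_1+\chi_2*P_2$, as in \cite[\S4]{Ar}. Here the $\chi_i$ are of class $C^{n_0}$ and supported in $B(1)$, and the $P_i$ are distributions supported at $e$, of some order $N_0$. Thus
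\[
\varphi=\sum_{i,j}\chi_i*(P_i*\varphi*\check P_j)*\check\chi_j .
\]
Apply \eqref{eq-smoothed} to each term. Integrating this identity shows that the main terms add up to $\int\varphi$.
\end{proof}

From now on, $N=\max\{4N_0,\,2n_0+2\dim G\}$.

\subsection{From kernels to periodic orbits}
For a function $\Psi$ on $G\times H'$, define
\[
\Psi_*(g)=\sum_{kH:\ k^{-1}gk\in H'}\ \int_H\Psi\big(kl,(kl)^{-1}g\,kl\big)\,dl .
\]

\begin{lem}\label{lem-push}
Let $\Psi$ be non-negative, or bounded with compact support.
\begin{itemize}
\item[(i)] $\int_G\Psi_*\,dm_G=\int_G\int_H\Psi(k,h)\Delta(h)\,dh\,dm_G(k)$.
\item[(ii)] $\Theta_{\Psi_*}(x)=\int\sum_{k:\,xk=y}\Psi(k,h)\,d\mu(y,h)$.
\item[(iii)] If $\Psi$ vanishes outside $B(\eta)\times W$, with $\eta\le1$, then $\Psi_*$ vanishes outside $B(\eta)WB(\eta)$, and $\|\Psi_*\|_\infty\ll\eta^{\dim H}\|\Psi\|_\infty$.
\item[(iv)] If $\Psi$ is smooth with compact support in $B(1)\times\{\sigma\ge\sigma_0\}$, then $\Psi_*$ is smooth and $\mathcal N_{N_0}(\Psi_*)\ll\sigma_0^{-N}\|\Psi\|_{C^N}$.
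\end{itemize}
\end{lem}
\begin{proof}
The group $H$ acts freely and properly on $G\times H'$ by $(k,h)l=(kl,l^{-1}hl)$. The map $q(k,h)=khk^{-1}$ is invariant. Along the curve $(ke^{tV_1},e^{tV_2}h)$, with $V_1\in\fq$ and $V_2\in\fh$, its right-trivialized derivative is
\begin{equation}\label{eq-dq}
\Ad(k)\big((1-\Ad h)V_1+V_2\big).
\end{equation}
So $q$ induces a local diffeomorphism $(G\times H')/H\to G$ with Jacobian $\Delta(h)$. The function $\Psi_*$ is obtained by integrating $\Psi$ over the $H$-orbits and then summing over the fibres of this map. This proves (i), which is Weyl's integration formula. It also proves the smoothness in (iv).

For (ii), substitute $h=k^{-1}tk$ in $\sum_{t\in\Gamma_x}\Psi_*(t)$. The condition $t\in\Gamma_x$ becomes $yh=y$, where $y=xk$. The map $k\mapsto xk$ sends each coset of $H$ onto an $H$-orbit $O$, and locally carries Haar measure to $L_O$. This gives (ii).

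Part (iii) follows from Lemma \ref{lem-H}(ii), since $\{l\in H:kl\in B(\eta)\}$ has measure $O(\eta^{\dim H})$.

For (iv), let $V\in\fg$ and write $\Ad(k^{-1})V=V'+V''$ with $V'\in\fq$ and $V''\in\fh$. Consider the two vector fields on $G\times H'$ that are tangent at $(k,h)$ to the curves
\begin{equation}\label{eq-lifts}
\big(ke^{tR(h)V'},\ e^{tV''}h\big)\qquad\text{and}\qquad\big(ke^{t(R(h)-1)V'},\ he^{tV''}\big).
\end{equation}
Both are $H$-invariant. By \eqref{eq-dq}, the first is mapped by $q$ to the field generating $g\mapsto e^{tV}g$. Since $R(h)-1=((\Ad h^{-1}-1)|_\fq)^{-1}$, the second is mapped to the field generating $g\mapsto ge^{tV}$. Hence a left or right derivative of $\Psi_*$ equals $(\widetilde V\Psi)_*$, where $\widetilde V$ is one of these two fields.

For $Z\in\fh$, the derivative of $R(he^{tZ})$ at $t=0$ is $(R(h)-1)(\ad Z)R(h)$. So the derivatives of $R$ of order $j$ are $O(\sigma^{-j-1})$. The other coefficients in \eqref{eq-lifts} have bounded derivatives for $k\in B(1)$, because $H$ acts on $\fh$ through a compact group. Applying at most $2N_0$ such fields therefore costs at most $\sigma_0^{-4N_0}$, and (iii) finishes the proof.
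\end{proof}

Unfolding also gives, for $E\subset X$, $y\in X$ and $\psi\ge0$ on $G$,
\begin{equation}\label{eq-unfold}
\int_E\ \sum_{k:\,xk=y}\psi(k)\,dm_\Gamma(x)=\int_G\psi(k)\mathbf 1_E(yk^{-1})\,dm_G(k).
\end{equation}

\subsection{An upper bound}
The next estimate needs no lower bound on $\sigma$.

\begin{prop}\label{prop-upper}
Let $S\ge1$, $0<\eta\le1$ and $E\subset X_S$. Let $W\subset U(Y)$ be covered by $n_W$ translates of $H\cap B(\eta)$. Then
\[
\mu(E\times W)\ll n_W\eta^{\dim H}e^{\delta(Y)}\Big(m_\Gamma\big(EB(\eta)\big)+\eta^{-N}S^r\xi(Y)\Big).
\]
\end{prop}
\begin{proof}
Take $\Psi(k,h)=\mathbf 1_{B(\eta)}(k)\mathbf 1_W(h)/m_G(B(\eta))$. By Lemma \ref{lem-push}(ii) and \eqref{eq-unfold},
\[
\mu(E\times W)\le\int_{EB(\eta)}\Theta_{\Psi_*}\,dm_\Gamma .
\]
Let $\chi\ge0$ be smooth and supported in $B(\eta)$, with integral one and $\|\chi\|_{C^{n_0}}\ll\eta^{-n_0-\dim G}$. Put $W^+=B(2\eta)WB(2\eta)\subset\mathcal D(Y)$. By Lemma \ref{lem-push}(iii),
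\[
\Psi_*\ll\eta^{\dim H-\dim G}\,\chi*\mathbf 1_{W^+}*\check\chi .
\]
Lemma \ref{lem-vol} gives $m_G(W^+)\ll n_W\eta^{\dim G}e^{\delta(Y)}$. Hence \eqref{eq-smoothed} yields
\[
\Theta_{\Psi_*}(x)\ll n_W\eta^{\dim H}e^{\delta(Y)}\big(1+\eta^{-N}\xi(Y)\omega(x)\big).
\]
Integrate over $EB(\eta)\subset X_{S+1}$ and use Lemma \ref{lem-omega}.
\end{proof}

Together with Lemma \ref{lem-low}, this gives
\begin{equation}\label{eq-mass}
\mu_c(X\times W)\ll n_W\eta^{\dim H}e^{\delta(Y)}\big(1+\eta^{-N}\langle Y\rangle^r\xi(Y)\big),
\qquad
\mu_c(X\times U(Y))\ll\langle Y\rangle^re^{\delta(Y)}.
\end{equation}

\section{Equidistribution of periodic orbits}

\subsection{Smooth weights}

\begin{proof}[Proof of Theorem \ref{thm-general}(i)]
Let $S=C\langle Y\rangle$. We take the constant $C$ so large that
\[
S-1\ge S_0,\qquad S-1\ge(C_1+1)(2+\|Y\|),\qquad e^{-c(S-1)}\le\xi(Y).
\]
The last condition can be met because $\log\xi$ is Lipschitz.

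Fix a smooth $\psi\ge0$ of integral one, supported in $B(1)$. For $x\in X$ put $\Psi_x(k,h)=\psi(k)\Phi(xk,h)$ and $\varphi_x=(\Psi_x)_*$. By Lemma \ref{lem-push}(iii), (iv) and Proposition \ref{prop-kernel},
\[
\Big|\Theta_{\varphi_x}(x)-\int\varphi_x\,dm_G\Big|\ll\sigma_0^{-N}\|\Phi\|_{C^N}e^{\delta(Y)}\xi(Y)\,\omega(x).
\]
Integrate over $x\in X_S$, and put $w(y)=\int\psi(k)\mathbf 1_{X_S}(yk^{-1})\,dm_G(k)$. By Lemma \ref{lem-push}(i), (ii), formula \eqref{eq-unfold} and Lemma \ref{lem-omega},
\begin{equation}\label{eq-trunc}
|\mu(w\Phi)-\nu(w\Phi)|\ll\sigma_0^{-N}\|\Phi\|_{C^N}S^re^{\delta(Y)}\xi(Y).
\end{equation}

The function $w$ takes values in $[0,1]$, equals $1$ on $X_{S-1}$ and vanishes outside $X_{S+1}$. So $\mu_c(w\Phi)=\mu_c(\Phi)$ by Lemma \ref{lem-low}. Also $|\nu(\Phi-w\Phi)|\ll\|\Phi\|_\infty e^{\delta(Y)}\xi(Y)$ by (R2) and Lemma \ref{lem-H}(iii). It remains to show that
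\begin{equation}\label{eq-nc}
(\mu-\mu_c)\big(X_{S+1}\times U(Y)\big)\ll S^{2r}e^{\delta(Y)}\xi(Y).
\end{equation}

Put $S'=(C_2+1)(S+1)+1$ and $E=X_{S'}\setminus X_{2S+1}$. Let $y\in X_{S+1}$ lie on a non-compact orbit and be fixed by some $h\in U(Y)\cap H'$. Then $|Y_h|_\Gamma\ge1$. Lemma \ref{lem-out} gives $Z_1\in\fa_H$ with $\|Z_1\|\le C_2(S+1)$ and $ye^{Z_1}\notin X_{2S+2}$. So $ye^Z\in E$ whenever $\|Z-Z_1\|\le1$, and
\[
\int_{Z\in\fa_H,\ \|Z\|\le S'}\mathbf 1_E(ye^Z)\,dZ\gg1 .
\]
Integrate this against $\mu-\mu_c$ on $X_{S+1}\times U(Y)$. Since $\mu$ is $A_H$-invariant, the left side of \eqref{eq-nc} is $O\big(S^r\mu(E\times U(Y))\big)$. By Proposition \ref{prop-upper} with $\eta=1$ and by (R2),
\[
\mu(E\times U(Y))\ll e^{\delta(Y)}\big(e^{-2cS}+S^r\xi(Y)\big).
\]
This proves \eqref{eq-nc}.
\end{proof}

\subsection{Convex sets}

\begin{proof}[Proof of Theorem \ref{thm-general}(ii)]
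Take $\xi$ from Fact \ref{fact-mix} and $\kappa=\kappa_0/(2N+1)$. We may assume $|\Phi|_{Lip}=1$. Cut $\fa_H$ into equal cubes of diameter $1/2$. It suffices to prove the bound $O(\langle Y\rangle^{2r}e^{\delta(Y)-\kappa|Y|_\Gamma})$ when $\Omega$ lies in one cube and $Y\in\Omega$. Indeed, the sum of $\langle Y\rangle^{-r-1}$ over the cubes converges. If $|Y|_\Gamma<2$, this bound follows from \eqref{eq-mass} and Lemma \ref{lem-H}(iii). So assume $|Y|_\Gamma\ge2$, and put $\eta=e^{-\kappa|Y|_\Gamma}$.

Let $\mathcal B=\mathcal Z\cup\{h:Y_h\in\partial\Omega\}$. Let $\phi:H\to[0,1]$ be a mollification, at scale $\eta$, of the indicator of
\[
\{h:Y_h\in\Omega,\ \dist(h,\mathcal B)\ge2\eta\}.
\]
Then $\|\phi\|_{C^N}\ll\eta^{-N}$. The support of $\phi$ lies in $U(Y)$, and $\sigma\gg\eta$ on it by Lemma \ref{lem-H}(iv). The functions $\phi$ and $\mathbf 1_\Omega$ agree outside
\[
W=\{h:Y_h\in\Omega,\ \dist(h,\mathcal B)\le3\eta\}.
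\]
The set $\Omega$ is convex of bounded diameter, and $\mathcal Z$ is a finite union of closed subgroups of positive codimension. So $W$ is covered by $O(\eta^{1-\dim H})$ translates of $H\cap B(\eta)$, uniformly in $\Omega$ and $Y$.

Let $\Phi_\eta$ be a mollification of $\Phi$ at scale $\eta$, by right convolution on $G\times H$. Then $\|\Phi-\Phi_\eta\|_\infty\ll\eta$ and $\|\phi\Phi_\eta\|_{C^N}\ll\eta^{-N}$. Part (i) gives
\[
|\mu_c(\phi\Phi_\eta)-\nu(\phi\Phi_\eta)|\ll\eta^{-2N}\langle Y\rangle^{2r}e^{\delta(Y)}\xi(Y)=\eta\,\langle Y\rangle^{2r}e^{\delta(Y)}.
\]
Finally, $|\mathbf 1_\Omega\Phi-\phi\Phi_\eta|\ll\eta\mathbf 1_{U(Y)}+\mathbf 1_W$. By \eqref{eq-mass} and Lemma \ref{lem-H}(iii), the right side has integral $O(\eta\langle Y\rangle^re^{\delta(Y)})$ against both $\mu_c$ and $\nu$.
\end{proof}

\subsection{The converse}

\begin{proof}[Proof of Theorem \ref{thm-general}(iii)]
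Add the walls to the set $\mathcal E$ of Lemma \ref{lem-out}. In this proof, constants may depend on $f_1$ and $f_2$. Let $\epsilon>0$ be small in terms of $G$.

Let $N^+$ and $N^-$ be the unipotent subgroups attached to $\Sigma^+$ and $-\Sigma^+$. The lattice $\Gamma$ is Zariski dense, and the cell $N^+HN^-$ is Zariski open. So any two points of $X$ can be written $xn$ and $x(n^-l)^{-1}$, with $n\in N^+$, $n^-\in N^-$ and $l\in H$. By partitions of unity and bilinearity, we may assume that $f_1=\chi_x$ and $f_2=\chi'_x$, where
\[
\chi=\chi_0*[n],\qquad\chi'=\chi_0'*[(n^-l)^{-1}],
\]
and $\chi_0,\chi_0'$ are smooth and supported in $B(\epsilon)$. By \eqref{eq-corr},
\[
\int f_1(y)f_2(ye^Y)\,dm_\Gamma=\Theta_\varphi(x),\qquad\varphi=\chi_0*[ne^Yn^-l]*\check\chi_0'.
\]
Put $h_0=e^Yl$. Then
\[
ne^Yn^-l=(e^Yn^-e^{-Y})\cdot h_0\cdot(n^-l)^{-1}(e^{-Y}ne^Y)(n^-l).
\]
If $Y$ is far enough from the walls, the factors on both sides of $h_0$ lie in $B(\epsilon)$, and $\sigma\ge1/2$ on $U(Y_{h_0})$. So $\varphi$ is supported in $B(2\epsilon)h_0B(2\epsilon)$. Left and right derivatives of $\varphi$ fall on $\chi_0$ and $\chi_0'$. The first estimate of Lemma \ref{lem-vol} therefore gives $\mathcal N_j(\varphi)\ll_je^{-\delta(Y)}$ for all $j$.

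The vector fields \eqref{eq-lifts} have size $O(\|V\|)$ on $B(1)\times U(Y_{h_0})$. Following them from $(e,h_0)$, we write every element of $B(2\epsilon)h_0B(2\epsilon)$ as $khk^{-1}$, with $k\in B(1/2)$ and $\|Y_h-Y_{h_0}\|\le1/2$. Here $kH$ is the only coset for which $Y_h\in\fa^{++}$.

Fix $\beta\in C_c^\infty(G)$ with $\int_H\beta(kl')\,dl'=1$ for $k\in B(1/2)$. Let $\phi(h)$ be a fixed smooth function of $Y_h-Y_{h_0}$, supported in $U(Y_{h_0})$ and equal to $1$ when $\|Y_h-Y_{h_0}\|\le1/2$. Then $\Psi(k,h)=\beta(k)\phi(h)\varphi(khk^{-1})$ satisfies $\Psi_*=\varphi$. Put
\[
\Phi_Y(y,h)=e^{\delta(Y)}\sum_{k:\,xk=y}\Psi(k,h).
\]
The derivatives of $\varphi(khk^{-1})$ are combinations of left and right derivatives of $\varphi$, with coefficients depending only on $k$. So the $C^N$ norms of $\Phi_Y$ are bounded.

By Lemma \ref{lem-push}(i), (ii), we have $\mu(\Phi_Y)=e^{\delta(Y)}\Theta_\varphi(x)$ and $\nu(\Phi_Y)=e^{\delta(Y)}\int f_1\int f_2$. If $C$ is large, $Y_h\notin\mathcal E$ on the support of $\Phi_Y$. Then $\mu(\Phi_Y)=\mu_c(\Phi_Y)$ by Lemma \ref{lem-out}.
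\end{proof}

\section{Periodic tori and their multiplicities}

\begin{center}
\fbox{In this section $H=AM$, and $\xi$ is the rate of Fact \ref{fact-mix}.}
\end{center}

\begin{proof}[Proof of Theorems \ref{thm-count} and \ref{thm-equid}(i)]
The $A$-orbits $F$ in $\Gamma\backslash G/M$ correspond to the $H$-orbits $O=xH$ in $X$. The group $\Lambda(F)$ is the image of $\Gamma_x\cap H$ under $h\mapsto Y_h$. So $F$ is a periodic torus exactly when $O$ is compact.

Let $b=|\Gamma_x\cap M|$. At every point of $O$, each period in $\fa^{++}$ has $b$ preimages, and they lie in $H'$. The measure $L_O$ projects to $L_F/b$. Hence, for $\Omega\subset\fa^{++}$,
\begin{equation}\label{eq-dict}
\mu_c(\mathbf 1_\Omega f)=\sum_{F\in C(A)}|\Lambda(F)\cap\Omega|\int_Ff\,dL_F .
\end{equation}
Also $\nu(\mathbf 1_\Omega f)=\int f\,dm_\Gamma\int_\Omega J$. Theorem \ref{thm-equid}(i) now follows from Theorem \ref{thm-general}(ii). Theorem \ref{thm-count} is the case $f=1$.
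\end{proof}

To remove the multiplicity, we show that short periods are rare. These periods may lie on a wall. Let $E_S$ be the set of $x\in X$ fixed by some $h\in H$ with $0<\|Y_h\|\le S$.

\begin{lem}\label{lem-short}
There is $C_3>0$ such that $m_\Gamma(E_SB(\eta))\ll e^{C_3S}\eta+e^{-cS}$ for $S\ge S_0+1$ and $0<\eta\le1$.
\end{lem}
\begin{proof}
By (R2), the points of $E_S\setminus X_S$ contribute $O(e^{-cS})$. The other points are of the form $\Gamma g$, with $g\in B(S)$ and $\gamma=ghg^{-1}\in\Gamma\cap B(O(S))$. There are $e^{O(S)}$ such $\gamma$.

Fix one of them, and one corresponding pair $(g_0,h_0)$. For any other pair $(g,h)$, uniqueness of the Jordan decomposition gives $\Ad(g_0^{-1}g)Y_h=Y_{h_0}$. Two elements of $\fa$ that are conjugate under $G$ are conjugate under the Weyl group. So $g\in g_0Lk$, where $L$ is the centralizer of $Y_{h_0}$ and $k$ lies in a fixed finite subset of $K$.

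Only finitely many groups $L$ occur. Each is closed and of positive codimension, since $Y_{h_0}\ne0$. The set $L\cap B(O(S))$ is covered by $e^{O(S)}$ left translates of $L\cap B(1)$, and $m_G((L\cap B(1))kB(\eta))\ll\eta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-equid}(ii)]
On $\fa^+$ the function $\delta$ is linear. It has the form $\delta(Y)=\delta_0(Y\cdot Y_0)$, with $\delta_0>0$ and $Y_0\in\fa^{++}$ a unit vector. Hence
\begin{equation}\label{eq-concave}
\delta(Y)\le\delta_0\Big(T-\frac{\|Y-TY_0\|^2}{2T}\Big)\qquad(Y\in\Omega_T).
\end{equation}
As $|Y_0|_\Gamma>0$, this gives $\Err_\kappa(\Omega_T)\ll e^{(\delta_0-u)T}$ for some $u>0$.

By the Cartan integration formula, $\vol(D_T)$ is a constant multiple of the integral over $\Omega_T$ of $\prod_{\alpha\in\Sigma^+}(2\sinh\alpha(Y))^{\dim\fg_\alpha}$. In particular $\vol(D_T)\gg e^{\delta_0T}$. Both this density and $J(Y)$ are equal to
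\[
e^{\delta(Y)}\big(1+O(e^{-\min_{\alpha\in\Sigma^+}\alpha(Y)})\big).
\]
By \eqref{eq-concave}, $\int_{\Omega_T}J=C_G\vol(D_T)+O(e^{(\delta_0-u)T})$ after decreasing $u$. The formula with $n_T(F)$ now follows from part (i).

For the last assertion it suffices to prove, for large $T$ and some $u>0$, that
\begin{equation}\label{eq-excess}
\sum_{F\in C(A)}\big(n_T(F)-\min\{1,n_T(F)\}\big)\vol_\fa(F)\ll e^{(\delta_0-u)T}.
\end{equation}
Let $\epsilon>0$ be small. Call $Y\in\Omega_T$ \emph{central} if $\|Y-TY_0\|\le\epsilon T/2$. Let $n'(F)$ and $n''(F)$ count the central and the non-central periods of $F$ in $\Omega_T$. Then
\[
n_T(F)-\min\{1,n_T(F)\}\le n''(F)+n'(F)\mathbf 1_{n'(F)\ge2}.
\]
Cover $\Omega_T$ by $O(T^r)$ unit balls. By \eqref{eq-dict}, \eqref{eq-mass} and \eqref{eq-concave}, the terms $n''(F)$ contribute $O(T^{2r}e^{\delta_0(1-\epsilon^2/8)T})$ to \eqref{eq-excess}.

If $n'(F)\ge2$, the difference of two central periods is a non-zero period of length at most $\epsilon T$. By Lemma \ref{lem-low}, the corresponding $H$-orbit then lies in $E=E_{\epsilon T}\cap X_{C_1(1+T)}$. So the remaining terms are bounded by a sum of $O(T^r)$ quantities $\mu(E\times U(Y))$, with $Y$ central.

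Apply Proposition \ref{prop-upper} and Lemma \ref{lem-short} with $\eta=e^{-(C_3+1)\epsilon T}$ and $n_W\ll\eta^{-\dim H}$. For central $Y$ we have $|Y|_\Gamma\ge(|Y_0|_\Gamma-\epsilon)T$. Therefore
\[
\mu(E\times U(Y))\ll e^{\delta_0T}\Big(e^{-\epsilon T}+e^{-c\epsilon T}+T^re^{N(C_3+1)\epsilon T-\kappa_0(|Y_0|_\Gamma-\epsilon)T}\Big).
\]
For $\epsilon$ small enough, this proves \eqref{eq-excess}.
\end{proof}

\section{Class numbers and $\SL_d(\Z)$}

\begin{proof}[Proof of Corollary \ref{cor-class}]
Take $G=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$. Fix a signature $(r_1,r_2)$, and identify $\R^d$ with the algebra $\mathcal A=\R^{r_1}\times\mathbb C^{r_2}$. Then $X$ is the space of lattices of covolume one in $\mathcal A$. The group $H=\{h:\mathrm{Nm}\,h=1\}$, acting by multiplication, is a Cartan subgroup. If $p_h$ is the characteristic polynomial of $h$, then $\Delta(h)=|\disc p_h|$.

Both $\mu_c$ and $\nu$ are linear in the Haar measure of $H$, so we may normalize it as we wish. Give $\mathcal A^\times$ the measure $d^\times z$ with factors $dt/|t|$ at real places and $2\,ds\,dt/(s^2+t^2)$ at complex places. Give $\mathcal A^1=\{|\mathrm{Nm}|=1\}$ the measure $dh$ with $d^\times z=dh\,d\log|\mathrm{Nm}\,z|$, and restrict it to $H$.

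Suppose that $h\in H'$ fixes a lattice $x$. Then $p_h$ is integral, and $\Gamma_x\cap H$ is the group of norm one units of an order in $\Q[h]$. By Dirichlet's theorem, $xH$ is compact exactly when $p_h$ is irreducible.

Conversely, let $p_h$ be integral and irreducible. The lattices fixed by $h$ are the $Iz$, with $I$ a fractional ideal of $\Z[h]$ and $z\in\mathcal A^\times$. Those of covolume one in the class $[I]$ form a copy of $\mathcal O_I^\times\backslash\mathcal A^1$. Its measure is $2^{r_1}(2\pi)^{r_2}\mathrm{Reg}(\mathcal O_I)/w(\mathcal O_I)$, by the computation in the class number formula. Thus $\mu_c(X\times\{h\})=\mathcal V(p_h)$.

The map from roots to coefficients has Jacobian $|\disc|^{1/2}$. So the map $h\mapsto p_h$ pulls $da_1\cdots da_{d-1}$ back to $|\disc p_h|^{1/2}dh$. On $H'$ it has constant degree $r_1!\,r_2!\,2^{r_2}$ onto the separable polynomials of signature $(r_1,r_2)$ with constant term $(-1)^d$.

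The condition $p_h\in\mathcal P(Q)$ says that $Y_h$ lies in the bounded convex set
\[
\Omega=\Big\{Y=\mathrm{diag}(Y_1,\dots,Y_d)\in\fa_H:\ \sum_j|Y_j|\le2\log Q\Big\}.
\]
On $\Omega$ we have $\delta(Y)=\sum_{i<j}|Y_i-Y_j|\le(2d-2)\log Q$. Since $\Gamma$ is irreducible and $\delta(Y)\ll\|Y\|$, it follows that $\Err_\kappa(\Omega)\ll Q^{2d-2-u}$ for some $u>0$. Apply Theorem \ref{thm-general}(ii) with $\Phi=1$, divide by $r_1!\,r_2!\,2^{r_2}$, and sum over the signatures. This gives the asymptotic formula.

Finally, $\mathcal P(Q)$ lies between two cubes in $\R^{d-1}$ centred at $0$, with sides $\asymp Q$. The discriminant has degree exactly $2d-2$ in $(a_1,\dots,a_{d-1})$. So the integral is $\asymp Q^{2d-2}$.
\end{proof}

\begin{thebibliography}{ELMV}
\small
\bibitem[Ar]{Ar} J. Arthur, A trace formula for reductive groups I, \emph{Duke Math. J.} 45 (1978).
\bibitem[Bo]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.
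\bibitem[BT]{BT} A. Borel, J. Tits, \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I, \emph{Invent. Math.} 12 (1971).
\bibitem[Bow]{Bow} R. Bowen, The equidistribution of closed geodesics, \emph{Amer. J. Math.} 94 (1972).
\bibitem[DL22]{DL22} N.-T. Dang, J. Li, Equidistribution and counting of periodic flat tori, arXiv:2202.08323.
\bibitem[DL26]{DL26} N.-T. Dang, J. Li, Equidistribution and counting of periodic tori in the space of Weyl chambers, \emph{Comment. Math. Helv.} 101 (2026), 47--113; arXiv:2305.17070.
\bibitem[De1]{De1} A. Deitmar, A prime geodesic theorem for higher rank spaces, \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem[De2]{De2} A. Deitmar, A prime geodesic theorem for higher rank II: singular geodesics, arXiv:math/0410553.
\bibitem[DGS]{DGS} A. Deitmar, Y. Gon, P. Spilioti, A prime geodesic theorem for $\SL_3(\Z)$, \emph{Forum Math.} 31 (2019).
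\bibitem[DH]{DH} A. Deitmar, W. Hoffmann, Asymptotics of class numbers, \emph{Invent. Math.} 160 (2005).
\bibitem[DP]{DP} A. Deitmar, M. Pavey, Class numbers of orders in quartic fields, arXiv:math/0605111.
\bibitem[ELMV]{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel, A. Venkatesh, Distribution of periodic torus orbits and Duke's theorem for cubic fields, \emph{Ann. of Math.} 173 (2011).
\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, Counting closed geodesics in moduli space, \emph{J. Mod. Dyn.} 5 (2011).
\bibitem[GR]{GR} H. Garland, M. S. Raghunathan, Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups, \emph{Ann. of Math.} 92 (1970).
\bibitem[GN]{GN} A. Gorodnik, A. Nevo, Counting lattice points, \emph{J. Reine Angew. Math.} 663 (2012).
\bibitem[GGW]{GGW} Y. Guedes Bonthonneau, C. Guillarmou, T. Weich, SRB measures for Anosov actions, arXiv:2103.12127.
\bibitem[Hu]{Hu} H. Huber, Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen, \emph{Math. Ann.} 138 (1959).
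\bibitem[Hum]{Hum} T. Humbert, Measure of maximal entropy for minimal Anosov actions, arXiv:2503.03457.
\bibitem[KS]{KS} D. Kelmer, P. Sarnak, Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\R)$, \emph{J. Eur. Math. Soc.} 11 (2009).
\bibitem[KM]{KM} D. Kleinbock, G. Margulis, Logarithm laws for flows on homogeneous spaces, \emph{Invent. Math.} 138 (1999).
\bibitem[Kn]{Kn} G. Knieper, The uniqueness of the maximal measure for geodesic flows on symmetric spaces of higher rank, \emph{Israel J. Math.} 149 (2005).
\bibitem[Ma69]{Ma69} G. Margulis, Applications of ergodic theory to the investigation of manifolds of negative curvature, \emph{Funct. Anal. Appl.} 3 (1969).
\bibitem[Ma91]{Ma91} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MMO]{MMO} G. Margulis, A. Mohammadi, H. Oh, Closed geodesics and holonomies for Kleinian manifolds, \emph{Geom. Funct. Anal.} 24 (2014).
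\bibitem[Oh02]{Oh02} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002).
\bibitem[Oh25]{Oh25} H. Oh, Counting totally real units and eigenvalue patterns in $\SL_n(\Z)$ and $\mathrm{Sp}_{2n}(\Z)$ in thin tubes, arXiv:2505.13288.
\bibitem[OAI]{OAI} OpenAI, Equidistribution of prime-degree torus packets with arbitrary local type, preprint, 2026.
\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem[Sa]{Sa} P. Sarnak, Class numbers of indefinite binary quadratic forms, \emph{J. Number Theory} 15 (1982).
\bibitem[Sp]{Sp} R. Spatzier, \emph{Dynamical properties of algebraic systems: a study in closed geodesics}, thesis, Warwick, 1983.
\bibitem[TW]{TW} G. Tomanov, B. Weiss, Closed orbits for actions of maximal tori on homogeneous spaces, \emph{Duke Math. J.} 119 (2003).
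\end{thebibliography}

\end{document}
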